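# Large deviations for random growth without monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Jensen–Varadhan large deviation principle for the height function of one-dimensional driven lattice gases with arbitrary deterministic initial data. The dynamics may be any finite range exclusion process with speed change which preserves the Bernoulli measures, allows steps in the direction of the drift, and has a nonzero convex or concave flux. It need not be exactly solvable or attractive. The lower bound rests on a loss of memory estimate, which replaces monotone couplings: upstream of a disturbance, the law stays Bernoulli up to an exponentially small error in total variation. We also obtain the exact exponential rates of the moments for general initial data, including those of half-flat ASEP.

*MSC:* 60K35, 60F10, 82C22, 35L65.
*Keywords:* Interacting particle systems, large deviations, nonattractive dynamics, entropy production, half-flat initial data.

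## 1. Introduction

A one-dimensional driven lattice gas is a continuous time Markov process $\eta_t$ on $\{0,1\}^{\mathbb Z}$ in which particles are rearranged locally, at rates which may depend on their surroundings. Fix $R\ge2$ and rates $r(\xi,\xi')\ge0$, indexed by distinct $\xi,\xi'\in\{0,1\}^R$ and vanishing unless $\xi$ and $\xi'$ contain the same number of particles. For each $y\in\mathbb Z$, the block $\eta^y=(\eta(y+1),\dots,\eta(y+R))$ is replaced by $\xi'$ at rate $r(\eta^y,\xi')$. Writing $b_u$ for the Bernoulli weights of density $u$, the *flux* is
$$j(u)=\sum_{\xi,\xi'}b_u(\xi)\,r(\xi,\xi')\sum_{i}i(\xi_i'-\xi_i).$$
We make three assumptions.

**(A1)** The Bernoulli measures are invariant, in the usual local form: for some function $G$,
$$d(\xi):=\sum_{\xi'}\big[r(\xi',\xi)-r(\xi,\xi')\big]=G(\xi_1,\dots,\xi_{R-1})-G(\xi_2,\dots,\xi_R).$$

**(A2)** A particle can always step to an empty site on its left: for some $i_0<R$, the exchange of $\xi_{i_0}=0$ with $\xi_{i_0+1}=1$ has positive rate whatever the other entries are.

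**(A3)** The flux is convex and not identically zero.

Since $j$ is a polynomial vanishing at $0$ and $1$, it is strictly convex, and negative on $(0,1)$. Concave fluxes are covered by reflecting space. The *height function* is defined by $h(t,x)-h(t,x-1)=\eta_t(x)$, with $h(t,x)-h(0,x)$ equal to the net number of particles which have crossed the bond $(x,x+1)$ leftwards.

The basic example is the asymmetric simple exclusion process (ASEP), with right and left jump rates $p<q$. Here $j(u)=-\gamma u(1-u)$, where $\gamma=q-p$. If there is a leftmost particle, we may take for $h(t,x)$ the number $N_x(t)$ of particles at or to the left of $x$.

A second example is the model of Katz–Lebowitz–Spohn type [KLS] in which a particle jumps from $x+1$ to an empty site $x$ at rate $1+\delta(\eta(x-1)+\eta(x+2)-1)$. It has flux $-u(1-u)(1+\delta(2u-1))$ and satisfies (A1)–(A3) for $|\delta|\le1/3$. For $\delta\neq0$ it preserves neither the order of configurations nor the order of height functions.

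These models are expected to belong to the Kardar–Parisi–Zhang (KPZ) class. For ASEP much of what is known comes from exact formulas for the moments $\mathbb E[\tau^{mN_x(t)}]$, where $\tau=p/q$. They were derived for step data in [BCS], and for the *half-flat* data $\eta_0(x)=\mathbf 1_{x\in2\mathbb Z_{>0}}$ by Ortmann, Quastel and Remenik [OQR]. The fluctuations conjectured in [OQR] have since been established [DM], as has convergence to the KPZ fixed point [ACH].

For fixed $m$, however, the moments are governed by the rare events on which growth is slowed down by an amount of order $t$. Jensen [J] and Varadhan [V] proposed a description of these events which refers neither to solvability nor to special initial data. To state it, let $h^N(t,x)=N^{-1}h(Nt,Nx)$, interpolated linearly in $x$. We regard $h^N$ as an element of the Skorokhod space $D([0,T],C(\mathbb R))$, where convergence to a continuous path is locally uniform convergence.

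A *solution* is a Lipschitz function with $0\le h_x\le1$ and
$$h_t+j(h_x)=0\quad\text{a.e.}$$
A *subsolution* is defined in the same way, with $\le$ in place of $=$ in the equation. Fix $\rho\in(0,1)$ and set
$$s(u)=u\log\frac u\rho+(1-u)\log\frac{1-u}{1-\rho},\qquad Q(u)=\int_\rho^us'(v)j'(v)\,dv.$$
The *entropy production* of a solution is the distribution $\mathcal E=\partial_ts(h_x)+\partial_xQ(h_x)$, which does not depend on $\rho$. Its *cost* in an open set $O$ is
$$I(h;O)=\sup\{\mathcal E(\vartheta):\vartheta\in C_c^\infty(O),\ 0\le\vartheta\le1\}.$$
When this is finite, $\mathcal E$ is a Radon measure on $O$ and the cost is $\mathcal E_+(O)$. Given an initial profile $g$, put $I(h)=I(h;(0,T)\times\mathbb R)$ if $h$ is a solution with $h(0,\cdot)=g$, and $I(h)=\infty$ otherwise.

For the totally asymmetric case (TASEP), [J, V] proved the large deviation upper bound with rate $I$, and the lower bound at special solutions; see also [Vi], and [BBMN] for a related variational problem. Quastel and Tsai [QT] proved the full principle for TASEP from its determinantal transition probabilities. For ASEP with step data, Das and Zhu [DZ] used a Fredholm determinant to obtain the one-point result
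$$\lim_{t\to\infty}\frac1t\log\mathbb E\big[\tau^{mN_0(t)}\big]=-\gamma\,\frac{1-\tau^{m/2}}{1+\tau^{m/2}},\qquad m>0.\tag{1.1}$$

Our main result is the full principle for the whole class.

**Theorem 1.1.** *Assume (A1)–(A3). Let the initial data be deterministic, with $h^N(0,\cdot)\to g$ locally uniformly. Then $I$ has compact level sets, and for closed $\mathcal C$ and open $\mathcal O$,*
$$\limsup_{N\to\infty}\frac1N\log\mathbb P(h^N\in\mathcal C)\le-\inf_{\mathcal C}I,\qquad\liminf_{N\to\infty}\frac1N\log\mathbb P(h^N\in\mathcal O)\ge-\inf_{\mathcal O}I.$$

The upper bound contains the hydrodynamic limit, which we need along the way. The classical derivations of that limit require attractiveness [R, BGRS], a smooth solution [Y], or a diverging microscopic viscosity [FT]. Define
$$L(\sigma)=\max_{u\in[0,1]}\{\sigma u-j(u)\},\qquad U_tg(x)=\min_y\Big\{g(y)+tL\Big(\frac{x-y}t\Big)\Big\}.$$
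The minimum can be restricted to $|x-y|\le c_0t$, where $c_0=\max|j'|$.

**Corollary 1.2.** *For all $T,M,\varepsilon>0$ there is $c>0$ such that, for large $N$ and every initial configuration,*
$$\mathbb P\Big(\sup_{t\le T,\,|x|\le M}\big|h^N(t,x)-U_th^N(0,\cdot)(x)\big|>\varepsilon\Big)\le e^{-cN}.$$

The elementary way of slowing down growth is to do so along a line. Let $\theta(u)=\log\frac u{1-u}$, write $d\theta=du/(u(1-u))$, and set
$$\Psi(\sigma,a)=\int_0^1\big(\sigma u-a-j(u)\big)_+\,d\theta .$$
This function is convex, and nonincreasing in $a$. It vanishes when $a\ge L(\sigma)$. It is finite exactly when $a\ge\max\{0,\sigma\}$, and is then at most $\int|j|\,d\theta$.

If $0<\Psi<\infty$, the line $\sigma u-a$ meets the graph of $j$ at two points $u_-<u_+$, and $j'(u_-)<\sigma<j'(u_+)$. The *antishock*
$$W(t,x)=at+\max\{u_-(x-\sigma t),\,u_+(x-\sigma t)\}\tag{1.2}$$
is then a solution. An integration by parts shows that it produces entropy at rate $\Psi(\sigma,a)$. For $\lambda>0$ let
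$$L_\lambda(\sigma)=\inf_a\{a+\lambda^{-1}\Psi(\sigma,a)\},$$
and define $U_t^\lambda$ as $U_t$, with $L_\lambda$ in place of $L$.

**Theorem 1.3.** *In the setting of Theorem 1.1, for all $\lambda,t>0$ and $x\in\mathbb R$,*
$$\lim_{N\to\infty}\frac1N\log\mathbb E\big[e^{-\lambda h(Nt,Nx)}\big]=-\lambda\,U^\lambda_tg(x).$$
*In particular, for half-flat ASEP with $\tau\in(0,1)$ and any real $m>0$,*
$$\lim_{t\to\infty}\frac1t\log\mathbb E\big[\tau^{mN_{\lfloor xt\rfloor}(t)}\big]=-\max_{0\le v\le1/2}\Big\{mvx\log\frac1\tau+\gamma\,\frac{(1-\tau^{mv})(1-\tau^{m(1-v)})}{1-\tau^m}\Big\}.\tag{1.3}$$

At $x=0$ the right-hand side of (1.3) agrees with (1.1). The second term in the braces is the function found for TASEP on a ring by Derrida and Appert [DA]; see also [BD].

The main difficulty is the lower bound. Time reversal produces *some* microscopic initial state from which an antishock has the right probability, but we need this for *every* initial state. Without monotonicity there is no coupling which passes from one state to another. Instead we create, at small cost, a thin tube in which the law is exactly Bernoulli. We then prove that the unknown configuration outside cannot contaminate the tube (Proposition 5.2). That estimate and the upper bound both come from one inequality, for conditional entropies weighted by a function of the height.

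Several ideas are borrowed. Test functions of the height were used by De Lellis, Otto and Westdickenberg [DOW2] for Burgers' equation, and Lemma 3.2 is a quantitative form of their argument. Lemma 3.1 is a version of Tartar's commutation argument [T]. Localizing entropy through its conditional increments goes back at least to Holley and Stroock [HS], and time reversal is central in [J, V]. The blow-up in Section 4 is in the spirit of [DOW1]. Deviations are built along curves, for the directed landscape, in [DDV]. We do not treat nonproduct equilibria or fluxes which change convexity.

*Outline.* Section 2 proves the weighted entropy inequality. Section 3 contains the upper bound and Corollary 1.2. Section 4 describes solutions of finite cost. Section 5 proves the loss of memory estimate, which is used in Section 6 to bound the cost of one antishock from any initial state. The lower bound is completed in Section 7, and Theorem 1.3 is proved in Section 8.

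## 2. Weighted entropy inequality

Throughout, $C$ and $c$ are positive constants independent of $N$, and integer parts are omitted.

We construct the process from a Poisson clock at each $y$, whose rings carry independent marks selecting a move as a function of the current block. A discrepancy advances by fewer than $R$ sites per ring. Suppose that two processes have the same initial heights and clocks in an interval. Then up to time $t$ they agree at distance more than $D$ from its complement, except with probability at most
$$C(Ct/D)^{D/R}.\tag{2.1}$$
Also, $|h(t,x)-h(0,x)|$ is at most $R$ times the number of rings of $R$ clocks. We call this the *Poisson bound*.

Two symmetries preserve (A1)–(A3). One is $\eta(x)\mapsto1-\eta(1-x)$, which replaces $j(u)$ by $j(1-u)$. The other is passage to the *adjoint* rates $r^*(\xi,\xi')=r(\xi',\xi)$ followed by a reflection of space, which leaves $j$ unchanged.

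Let $\bar G(u)$ be the mean of $G$ under $b_u$. Since moves preserve $b_u$, the flux is the mean of $d(\xi)\sum_ii\xi_i$. By (A1) this equals $-\sum_i\mathrm{Cov}_u(G,\xi_i)$, so
$$\bar G'(u)=-\frac{j(u)}{u(1-u)},\qquad Q(u)=s'(u)j(u)+\bar G(u)-\bar G(\rho).\tag{2.2}$$

Consider now the process on a segment with sites $1,\dots,n$, keeping only the blocks $y=0,\dots,n-R$. Its state is $(h_0,\dots,h_n)$. The height $h_0$ does not move, and we allow it finitely many values. Let $\mathcal F_x=\sigma(h_0,\dots,h_x)$, and let $\partial$ be the set of sites within distance $R$ of an end.

A *flow* is an absolutely continuous family of strictly positive laws $\mu_t$, together with nonnegative probability fluxes $J$ along the moves of positive rate, such that $\partial_t\mu_t$ equals inflow minus outflow. For the process itself, $J=\mu r$. The *cost rate* of a flow is
$$\mathfrak c=\sum_{\text{moves}}H(J\,|\,\mu r),\qquad H(a|b)=a\log\frac ab-a+b.$$
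We will often use the inequality $az\le H(a|b)+b(e^z-1)$.

With $\mathbb E$ denoting expectation under $\mu_t$, define
$$u_x=\mu_t(\eta(x+1)=1\mid\mathcal F_x),\qquad m_y=\mu_t(\eta^y=\cdot\mid\mathcal F_y).$$
Let $J_y(\xi,\xi')$ be the flux of the move $\xi\to\xi'$ in block $y$, conditionally on $\mathcal F_y$. For the process itself, $J_y=rm_y$. Given a smooth function $\psi(t,x,h)\ge0$, we write $\psi_x=\psi(t,x,h_x)$ and study
$$\Phi(t)=\sum_{x=0}^{n-1}\mathbb E[\psi_x\,s(u_x)].$$

Its derivative is controlled by a functional of one block. For a strictly positive law $m$ on $\{0,1\}^R$, let $\varphi_i(\xi)$ be the ratio of the probabilities of $(\xi_1,\dots,\xi_i)$ under $m$ and $b_\rho$, with $\varphi_0=1$. Let $a=(a_0,\dots,a_{R-1})$, where $a_i$ is a function of $\xi_1,\dots,\xi_i$. Put $\Lambda_a=\sum_ia_i\log(\varphi_{i+1}/\varphi_i)$ and
$$\mathcal N(J,m;a)=\sum_{\xi,\xi'}J(\xi,\xi')\big(\Lambda_a(\xi')-\Lambda_a(\xi)\big)-\sum_\xi b_\rho(\xi)d(\xi)\sum_ia_i(\varphi_{i+1}-\varphi_i)(\xi).$$
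This is linear in $a$. When $J=rm$, the second term removes the linearization of the first at $m=b_\rho$.

With $u=m(\xi_1=1)$, we also set
$$\mathfrak c(J,m)=\sum_{\xi,\xi'} H(J|rm),\qquad\mathcal D(m)=\sum_{\xi,\xi'} r(\xi,\xi')\big(\sqrt{m(\xi)}-\sqrt{m(\xi')}\big)^2,\qquad\mathcal V(m)=|m-b_u|^2.$$
For constant $a$ we have
$$\mathcal N(J,m;1)=\sum J\log\frac{m(\xi')}{m(\xi)}-\sum r\,\big(m(\xi')-m(\xi)\big).$$
Applying the inequality above to the logarithm, and then to half of it, gives
$$\mathcal N(J,m;1)\le\min\{\mathfrak c(J,m),\ 2\mathfrak c(J,m)-\mathcal D(m)\}.\tag{2.3}$$

Finally, let $S_i=\xi_1+\dots+\xi_i$ and $\psi^y_i=\psi(t,y+i,h_y+S_i)$.

**Proposition 2.1.** *For any flow, $\bar{\mathfrak c}:=\sum_y\mathbb E\,\mathfrak c(J_y,m_y)$ is at most $\mathfrak c$, and*
$$\Phi'\le\sum_x\mathbb E[\partial_t\psi_x\,s(u_x)]+\sum_y\mathbb E\,\mathcal N(J_y,m_y;\psi^y)+\|\psi\|_\infty(\mathfrak c-\bar{\mathfrak c})+C\sum_{x\in\partial}\mathbb E\psi_x.$$

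*Proof.* Let $\pi_x$ be the conditional probability, given $\mathcal F_x$, of the actual value of $\eta(x+1)$. Put $\varpi_x=\pi_x/b_\rho(\eta(x+1))$, so that $\Phi=\sum_x\mathbb E[\psi_x\log\varpi_x]$.

Differentiating $\pi_x$ in time contributes nothing, because conditional probabilities sum to one. So $\Phi'$ is the first term in the statement plus the sum, over all moves $h\to h'$, of $J$ times the change in $\sum_x\psi_x\log\varpi_x$. For a move in block $y$, the terms $x<y$ do not change. The terms $y\le x<y+R$ give the first sum in $\mathcal N(J_y,m_y;\psi^y)$.

For $x\ge y+R$ the weight $\psi_x$ does not change. Fix $y,\xi,\xi'$, regard $J$ as a measure on $h$, and let $\pi^J_x$ be its conditional probabilities. By Jensen's inequality,
$$\sum_hJ\,\psi_x\log\frac{\pi_x(h')}{\pi_x(h)}\le\sum_hJ\,\psi_x\log\frac{\pi^J_x(h)}{\pi_x(h)}\le\|\psi\|_\infty\sum_hJ\log\frac{\pi^J_x(h)}{\pi_x(h)}.$$
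The second step holds because the middle expression is an average of nonnegative relative entropies. By the chain rule, the last sums add up over $x\ge y+R$ and $y,\xi,\xi'$ to $\mathfrak c-\bar{\mathfrak c}$, which is therefore nonnegative.

It remains to insert the second sum in $\mathcal N$. Its expectation, summed over $y$, is
$$\sum_x\mathbb E\Big[\psi_x(1-\varpi_x^{-1})\sum_{x-R<y\le x}\bar d_{y,x}\Big],$$
where $\bar d_{y,x}$ is $d(\eta^y)$ averaged under $b_\rho$ over the sites beyond $x+1$. For $x\notin\partial$ the inner sum telescopes, by (A1), to $G(\eta(x-R+2),\dots,\eta(x))-\bar G(\rho)$. This is $\mathcal F_x$-measurable, and $\mathbb E[1-\varpi_x^{-1}\mid\mathcal F_x]=0$, so these terms vanish. Each remaining term is at most $C\mathbb E\psi_x$ in absolute value. ∎

The next lemma evaluates $\mathcal N$ for slowly varying weights. Its second assertion, in which the error vanishes in equilibrium, is what will give exponential accuracy in Section 5.

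**Lemma 2.2.** *For $B,\delta>0$ there are $\delta',C_\delta>0$ with the following property. If $|A|,|\alpha|,|\beta|\le B$, $a_i\ge0$ and $|a_i-A-\alpha i-\beta S_i|\le\delta'$ for all $i$, then, with $u=m(\xi_1=1)$,*
$$\mathcal N(J,m;a)\le\alpha Q(u)+\beta\big(uQ(u)-j(u)s(u)\big)+\delta+C_\delta\big(\mathcal V(m)+\mathfrak c(J,m)\big).$$
*If $J=rm$, the term $\delta$ may be replaced by $\delta s(u)$.*

*Proof.* We first show that the main term is the exact value when $m=b_u$, $J=rm$ and $a_i=A+\alpha i+\beta S_i$. The constant $A$ contributes nothing. We have
$$\log(\varphi_{i+1}/\varphi_i)=s(u)+s'(u)(\xi_{i+1}-u).$$
A move preserves $\sum_iS_i\xi_{i+1}$, and it changes $\sum_ii\xi_{i+1}$ and $\sum_iS_i$ by opposite amounts. So the first sum in $\mathcal N$ equals $\alpha s'j-\beta(s-us')j$.

For the second sum, put $\chi(z)=\alpha+\beta z$. Then
$$\sum_i(\alpha i+\beta S_i)(\varphi_{i+1}-\varphi_i)=\sum_{k=1}^R\chi(\xi_k)(\varphi_R-\varphi_k).$$
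The terms with $\varphi_R$ contribute zero, since $\sum_k\chi(\xi_k)$ is conserved. By (A1), $\sum_k\sum_\xi b_\rho\varphi_k\chi(\xi_k)d$ telescopes in $k$ to $(\alpha+\beta u)(\bar G(u)-\bar G(\rho))$. Together with (2.2), this gives the claimed value.

Next, $a\ge0$ implies $\Lambda_a\le C$ and $-\Lambda_a(\xi)\le C(1-\log m(\xi))$. Moreover,
$$-J\log m\le2H(J|rm)+2r\sqrt m .$$
Hence $\mathcal N\le C(1+\mathfrak c(J,m))$.

If the first assertion were false, there would be a sequence of counterexamples with $\delta'\to0$ and $C_\delta\to\infty$. Along it $\mathcal V$ and $\mathfrak c$ tend to zero, and we may assume that the coefficients converge and that $m\to b_u$. If $0<u<1$, continuity gives a contradiction. If $u\in\{0,1\}$, then $m(\xi)\to0$ for every $\xi$ from which a move is possible. The bounds above show that the first sum in $\mathcal N$ has nonpositive upper limit. The second sum is continuous in $m$, and $s'j$ vanishes at $0$ and $1$, so we again have a contradiction.

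Finally, let $J=rm$. Near $m=b_\rho$ the function $\mathcal N$ is smooth in $m$ and vanishes to second order at $b_\rho$, for every $a$. There it differs from the main term by at most
$$C\sqrt{\mathcal V}\,\big(\sqrt{\mathcal V}+|u-\rho|\big)+C\delta'(u-\rho)^2.$$
This suffices, because $s(u)\ge2(u-\rho)^2$. Away from $b_\rho$, the sum $s(u)+\mathcal V(m)$ is bounded below, and we apply the first assertion with a smaller $\delta$. ∎

The last lemma of this section takes the place of the one-block estimate. It holds because $u_x$ is almost a martingale in $x$.

**Lemma 2.3.** *Let $k_x=k(x,h_x)$, where $\log k$ is Lipschitz with constant $\varepsilon\le1$. Then for $0<\delta<1$,*
$$\sum_y\mathbb E[k_y\mathcal V(m_y)]\le C(\delta+\varepsilon)\sum_x\mathbb E[k_xs(u_x)]+\frac C\delta\sum_y\mathbb E[k_y\mathcal D(m_y)]+C\sum_{x\in\partial}\mathbb Ek_x.$$

*Proof.* Comparing $m_y$ with $b_{u_y}$ one site at a time gives
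$$\mathcal V(m_y)\le C\sum_{x=y}^{y+R-2}\mathbb E[(u_{x+1}-u_x)^2\mid\mathcal F_y].$$
Let $\bar u_x=u_x-\rho$ and $\Delta_x=\mathbb E[u_{x+1}\mid\mathcal F_x]-u_x$. Then
$$\mathbb E[k_x(u_{x+1}-u_x)^2]=\mathbb E[k_x(\bar u_{x+1}^2-\bar u_x^2)]-2\mathbb E[k_x\bar u_x\Delta_x].$$
Sum the first term on the right by parts. Bound the second using $2|\bar u_x\Delta_x|\le\delta\bar u_x^2+\Delta_x^2/\delta$.

Now $\Delta_x$ is the difference between the conditional probabilities of the patterns $01$ and $10$ at the sites $x+1,x+2$. By (A2) and the Cauchy–Schwarz inequality, $\mathbb E[\Delta_x^2\mid\mathcal F_y]\le C\mathcal D(m_y)$ for $y=x+1-i_0$. The lemma follows. ∎

## 3. Upper bound

For a probability measure $\nu$ on $[0,1]$, write $\langle\cdot\rangle$ for its averages and set
$$\Gamma(\nu)=\langle uQ-js\rangle-\langle u\rangle\langle Q\rangle+\langle j\rangle\langle s\rangle=\frac12\iint D(u,v)\,\nu(du)\nu(dv).$$
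Here
$$\begin{aligned}D(u,v)&=(u-v)(Q(u)-Q(v))-(j(u)-j(v))(s(u)-s(v))\\&=\frac12\int_v^u\!\!\int_v^u\big(s'(z)-s'(z')\big)\big(j'(z)-j'(z')\big)\,dz\,dz'.\end{aligned}$$
By strict convexity, $D(u,v)>0$ for $u\ne v$. Thus $\Gamma(\nu)>0$ unless $\nu$ is a point mass.

**Lemma 3.1.** *Let $h$ be Lipschitz in $O$. Let $\nu_{t,x}$ be a measurable family of probability measures with $h_x=\langle u\rangle$ and $h_t=-\langle j\rangle$ a.e. Suppose that $I_0<\infty$ and*
$$-\iint\big[\partial_t\psi\,\langle s\rangle+\partial_x\psi\,\langle Q\rangle+\partial_h\psi\,\langle uQ-js\rangle\big]\,dt\,dx\le I_0\tag{3.1}$$
*for all smooth $\psi(t,x,h)\in[0,1]$ with bounded derivatives and compact support in $(t,x)\in O$, the derivatives being evaluated at $h(t,x)$. Then $h$ is a solution and $I(h;O)\le I_0$.*

*Proof.* Let $h^\varepsilon$ be a mollification of $h$, and take
$$\psi(t,x,z)=\tfrac12\vartheta(t,x)\big(1+\sin\lambda(z-h^\varepsilon(t,x))\big).$$
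Letting $\varepsilon\to0$ in (3.1) gives
$$-\frac12\iint\big[\vartheta_t\langle s\rangle+\vartheta_x\langle Q\rangle\big]-\frac\lambda2\iint\vartheta\,\Gamma(\nu)\le I_0.$$
Since $\lambda\in\mathbb R$ is arbitrary, $\Gamma(\nu)=0$ a.e., and so $\nu=\delta_{h_x}$. Now take $\psi$ independent of $h$. ∎

Conversely, a solution of finite cost satisfies (3.1) with $\nu=\delta_{h_x}$ and $I_0=I(h;O)$, by the chain rule. Applying Lemma 3.1 to the Young measure of a sequence of derivatives, we see that *a locally uniform limit of solutions of cost at most $I_0$ in $O$ is again such a solution*. In particular, $I$ has compact level sets.

*Proof of the upper bound in Theorem 1.1.* The Poisson bound gives exponential tightness, and shows that discontinuous paths have infinite rate. So it suffices to prove the following. If all neighborhoods of a continuous path $h$ have probability at least $e^{-N(I_0+o(1))}$ along a subsequence, then $I(h)\le I_0$.

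Fix a bounded window $O=(0,T)\times(-M_0,M_0)$. Choose $\varepsilon_N\to0$ so that the event $\{\sup_O|h^N-h|\le\varepsilon_N\}$ still has that probability. By (2.1), the same is true for the process on a segment $(-MN,MN]$ with $M$ large.

Condition this process on the event. By Girsanov's formula and the joint convexity of $H$, its one-time laws and mean fluxes satisfy
$$\int_0^{NT}\mathfrak c\,dt\le N(I_0+o(1)).$$
To make the laws strictly positive, mix in, with weight $1/N$, the process started from the uniform law. By convexity the bound persists.

Proposition 2.1 with $\psi\equiv1$, together with (2.3), gives $\int\sum_y\mathbb E\mathcal D(m_y)\,dt\le CN$. Lemma 2.3 with $k\equiv1$ and $\delta=N^{-1/2}$ then gives
$$\int_0^{NT}\sum_y\mathbb E\big[\mathcal V(m_y)+\mathfrak c(J_y,m_y)\big]\,dt\le CN^{3/2}=o(N^2).\tag{3.2}$$

Pass to a subsequence along which the laws of $u_{Nx}$ at time $Nt$ converge to a Young measure $\nu_{t,x}$. By (3.2), $J_y$ is close on average to $rb_{u_y}$. Computing the space and time increments of the mean height, we obtain $h_x=\langle u\rangle$ and $h_t=-\langle j\rangle$ in $O$.

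Now let $\psi$ be as in Lemma 3.1, and use the weight $\kappa+\psi(t/N,x/N,h/N)$, where $\kappa>0$. On a block it can be written as $w_y+a/N$, where $w_y\in[0,1+\kappa]$ is $\mathcal F_y$-measurable and
$$a_i=A+i\,\partial_x\psi+S_i\,\partial_h\psi+O(1/N)\ge0$$
for a large constant $A$. Apply (2.3) to the first part and Lemma 2.2 to the second. Proposition 2.1 gives
$$\Phi'\le(1+\kappa)\mathfrak c+C\kappa+\frac1N\sum_y\mathbb E\Big[\big(\partial_t\psi\,s+\partial_x\psi\,Q+\partial_h\psi\,(uQ-js)\big)(u_y)+\delta+C_\delta\big(\mathcal V+\mathfrak c(J_y,m_y)\big)\Big].$$
At times $0$ and $NT$ we have $\Phi=O(\kappa N)$. Integrate in time, divide by $N$, and use (3.2). Letting $N\to\infty$ and then $\delta,\kappa\to0$ yields (3.1). Lemma 3.1 gives $I(h;O)\le I_0$, and $M_0$ was arbitrary. ∎

Call a point $z$ *$\kappa$-defective* for $h$ if there are $\alpha,v$ with $\alpha+j(v)\le-\kappa<0$ and
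$$h(z+(t,x))\ge h(z)+\alpha t+vx-o(|t|+|x|).\tag{3.3}$$
Necessarily $v\in[0,1]$. A point is *defective* if this holds for some $\kappa>0$. A solution without defective points is a viscosity solution, since by convexity every subsolution in our sense is a viscosity subsolution. We will use the standard comparison principle for Lipschitz viscosity solutions [CL].

**Lemma 3.2.** *For each $\kappa>0$ there is $c_\kappa>0$ such that, at every $\kappa$-defective point $z$ of a solution of finite cost, $\mathcal E_+(B_\delta(z))\ge c_\kappa\delta$ for all small $\delta$.*

*Proof.* Take $z=0$ and $h(z)=0$. For small $\varepsilon>0$, put
$$\vartheta=\Big(\frac{\varepsilon\delta}2+\alpha t+vx-\frac\varepsilon\delta(t^2+x^2)-h\Big)_+\quad\text{on }B_\delta.$$
For small $\delta$ this function has compact support in $B_\delta$ and is at most $\varepsilon\delta$. The set $\Omega=\{\vartheta>0\}$ has area at least $c\varepsilon^2\delta^2$.

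Let $\nu$ be the distribution of $h_x$ on $\Omega$. Since $\iint\nabla\vartheta=0$, we have $\langle u\rangle=v+O(\varepsilon)$ and $\langle j\rangle=-\alpha+O(\varepsilon)$. Hence $\langle j\rangle-j(\langle u\rangle)\ge\kappa/2$. By compactness, $\Gamma(\nu)$ is bounded below by a positive constant depending only on $\kappa$. On the other hand,
$$\varepsilon\delta\,\mathcal E_+(B_\delta)\ge\mathcal E(\vartheta)=|\Omega|\big(\Gamma(\nu)+O(\varepsilon)\big).$$
Choosing $\varepsilon$ small in terms of $\kappa$ finishes the proof. ∎

*Proof of Corollary 1.2.* By Lemma 3.2, a solution of zero cost is the viscosity solution $U_tg$. Since the level sets of $I$ are compact, the upper bound gives the estimate along any sequence of initial data with a limiting profile. After normalizing $h(0,0)=0$, every sequence of initial data has such a subsequence. This gives the uniformity. ∎

We will use this subsequence argument again to make estimates uniform in the initial data.

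## 4. Solutions of finite cost

By mollification, a subsolution $w$ satisfies
$$\frac d{dt}w(t,\gamma(t))\le L(\gamma'(t))\quad\text{a.e.}\tag{4.1}$$
along every Lipschitz curve $\gamma$. We show that a solution of finite cost is determined by how much it falls short of this bound on countably many curves.

**Proposition 4.1.** *Let $I(h)<\infty$. There are Lipschitz curves $\gamma_i$ and Borel sets $E_i\subset(0,T)$, $i\ge1$, such that the graphs of the $\gamma_i$ over the $E_i$ are disjoint and the following holds. Write*
$$a_i=\tfrac d{dt}h(t,\gamma_i(t)),\qquad\Psi_i=\Psi(\gamma_i',a_i)\mathbf 1_{E_i},\qquad\Delta_i=(L(\gamma_i')-a_i)\mathbf 1_{E_i}.$$

*(a) We have $\sum_i\int\Psi_i\,dt\le I(h)$, and $\Delta_i^2\le C\Psi_i$ a.e.*

*(b) Let $w$ be a subsolution with $w(0,\cdot)\le h(0,\cdot)$, and put $D_i(t)=(w-h)(t,\gamma_i(t))$. Let $e\ge0$ be integrable. Suppose that, for each $i$, $D_i'(t)\le e(t)$ for a.e. $t\in E_i$ with $D_i(t)>0$. Then $w(t,\cdot)\le h(t,\cdot)+\int_0^te$.*

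*Proof.* Call $x$ a *corner* of $h(t,\cdot)$ if it is a local minimum of $h(t,y)-vy$ for two different values of $v$. For rationals $v_1<v_2$ and a closed rational interval, let $m_k(t)$ be the minimum of $h(t,y)-v_ky$ over the interval. At the times when the two minima are attained at a common interior point, that point is
$$\gamma(t)=\frac{m_1(t)-m_2(t)}{v_2-v_1}.$$
The right-hand side is Lipschitz in $t$. Enumerate these curves and sets of times, and remove repeated points. The resulting graphs are disjoint and cover all the corners.

(a) Fix one curve $\gamma$ with its set $E$. For a.e. $t\in E$ the following statements hold.

- The derivatives $\sigma=\gamma'(t)$ and $a=\frac d{dt}h(t,\gamma(t))$ exist, and $m_k'(t)=a-v_k\sigma$ for $k=1,2$.
- The restriction of $\mathcal E_+$ to the graph of $\gamma$ has a density $\epsilon(t)$ with respect to $dt$ at $t$.
- The rest of $\mathcal E_+$ gives mass $o(\delta)$ to $B_\delta(t,\gamma(t))$ [AFP, Section 2.9].

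Let $\tilde h$ be a subsequential limit, as $\delta\to0$, of $\delta^{-1}\big(h(t+\delta t',\gamma(t)+\delta x)-h(t,\gamma(t))\big)$. We rename $t'$ as $t$. By the remark after Lemma 3.1, $\tilde h$ is a solution with zero cost off the line $x=\sigma t$, and with cost at most $\epsilon$ per unit time. Also,
$$\tilde h(t,\sigma t)=at,\qquad\tilde h(t,x)\ge at+v_k(x-\sigma t),\quad k=1,2.$$

Applying (4.1) along $x=j'(v_k)t$ gives $j(v_k)\le\sigma v_k-a$. Fix $v\in(v_1,v_2)$, so that $\kappa:=\sigma v-a-j(v)>0$. Extend $j$ to a strictly convex superlinear function on $\mathbb R$, and let $u_-<v<u_+$ be the roots of $j(u)=\sigma u-a$.

On the quadrant $\{t>t_0,\ x>\sigma t\}$, compare $\tilde h$ with
$$at+\min\{u_+(x-\sigma t),\ v(x-\sigma t)+\kappa(t-t_0)\}.$$
This is a minimum of two affine solutions of the extended equation, and it lies below $\tilde h$ on the boundary. By Lemma 3.2 and the comparison principle, it lies below $\tilde h$ in the quadrant. Letting $t_0\to-\infty$ gives $\tilde h\ge at+u_+(x-\sigma t)$ there. In particular $u_+\le1$. The opposite inequality is (4.1) along lines of speed $j'(u_+)$.

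The same argument applies on the left, so $\tilde h$ is the antishock (1.2). Hence $\Psi(\sigma,a)\le\epsilon$. Integrating over the disjoint graphs proves the first claim.

For the second claim, $\Delta_i$ is the maximum of $\sigma u-a-j(u)$, which vanishes at $u_\pm\in[0,1]$. This function has Lipschitz constant at most $2c_0$, so its positive part has integral at least $c\Delta_i^2$.

(b) Let $M(t)=\sup_x(w-h)(t,x)$, which is Lipschitz. For a finite set $S$ of indices, let $\Delta_S=\sup_{i\notin S}\Delta_i$. We claim that, for $0<t_1<t_2<T$,
$$M(t_2)\le\max\Big\{M(t_1),\max_{i\in S}\max_{[t_1,t_2]}D_i\Big\}+\int_{t_1}^{t_2}\Delta_S\,dt.\tag{4.2}$$

Let $w^\varepsilon$ be a mollification of $w$, which is again a subsolution. For $|\zeta|<\varepsilon/2$, put
$$\phi_\zeta=w^\varepsilon+\zeta x-\varepsilon\sqrt{1+x^2},\qquad m_\zeta(t)=\min_x(h-\phi_\zeta)(t,x).$$
If $m_\zeta'(t)$ exists, then (3.3) holds at every minimizer, with $\alpha=\partial_t\phi_\zeta+m_\zeta'$ and $v=\partial_x\phi_\zeta$. Moreover, $\alpha+j(v)\le m_\zeta'+C\varepsilon$. So if $m_\zeta'(t)<-C\varepsilon$, every minimizer is defective.

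The time marginal of $\mathcal E_+$ has finite upper density at a.e. $t$. By Lemma 3.2, there are only countably many defective points at such a time. A point which is a minimizer for two values of $\zeta$ is a corner. Hence, at such a time, only countably many $\zeta$ have a defective minimizer which is not a corner.

By Fubini's theorem we may therefore fix $\zeta$ so that, for a.e. $t$, either $m_\zeta'(t)\ge-C\varepsilon$ or some minimizer is a point $\gamma_i(t)$ with $t\in E_i$. In the latter case, restricting (3.3) to the curve gives $\alpha+v\gamma_i'=a_i$. Thus $\alpha+j(v)\ge-\Delta_i$. If $i\notin S$, it follows that $m_\zeta'\ge-\Delta_S-C\varepsilon$. If $i\in S$, then $m_\zeta(t)\ge-D_i(t)-O(\varepsilon)$. Integrating, and using $m_\zeta\to-M$ as $\varepsilon\to0$, proves (4.2).

Now apply (4.2) with $S=\{i\le n:t_1\in E_i\}$, and let $t_2\downarrow t_1$. By Lebesgue's differentiation theorem and the hypothesis on the $D_i$, we obtain
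$$M'(t_1)\le e(t_1)+\sup_{i>n}\Delta_i(t_1)$$
for a.e. $t_1$ with $M(t_1)>0$. The last term tends to zero a.e. as $n\to\infty$, by (a). This proves (b). ∎

**Corollary 4.2.** *If $I(h)<\infty$ and $\lambda>0$, then $h(t,x)\ge U_t^\lambda g(x)-I(h)/\lambda$.*

*Proof.* The function $L_\lambda$ is convex, and $\max\{0,\sigma\}\le L_\lambda(\sigma)\le L(\sigma)$. Hence $w(t,x)=U_t^\lambda g(x)$ is a subsolution, and it satisfies (4.1) with $L_\lambda$ in place of $L$. Since $L_\lambda(\gamma_i')\le a_i+\Psi_i/\lambda$ on $E_i$, Proposition 4.1(b) applies with $e=\lambda^{-1}\sum_i\Psi_i$. ∎

The two bounds on $L_\lambda$ coincide for $|\sigma|\ge c_0$. So the minimum defining $U^\lambda_t$ can also be restricted to $|x-y|\le c_0t$.

## 5. Loss of memory

Let $P_t$ and $P_t^*$ be the semigroups of the height process and of its adjoint. Fix $u_\pm\in(0,1)$, and write $[f]=f(u_+)-f(u_-)$.

For $X\in\mathbb Z$, let $\Pi_X$ be the following measure on height functions. The value $h(X)$ is distributed by counting measure on $\mathbb Z$. The increments are independent, with density $u_-$ at the sites $x\le X$ and density $u_+$ at the sites $x>X$. The measure
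$$\Pi=\exp\big\{[\theta]\,h(X)+[\log(1-u)]\,X\big\}\,\Pi_X$$
does not depend on $X$, and every local move preserves it. When $u_-=u_+=\rho$, we denote it by $\mathfrak m_\rho$.

**Lemma 5.1.** *If $F$ is bounded and vanishes for large $|h(0)|$, then the measure $F\,\Pi$ evolves in time $t$ to $e^{-t[\bar G]}(P_t^*F)\,\Pi$.*

*Proof.* Let $F$ and $\phi$ be local, and let $\mathcal L,\mathcal L^*$ be the two generators. Reversing each move gives, for large $n$,
$$\int F\,\mathcal L\phi\,d\Pi=\int\phi\,\Big(\mathcal L^*F+F\sum_{|y|\le n}d(\eta^y)\Big)d\Pi.$$
By (A1), the sum is the difference of two distant copies of $G$. They are independent of $F\phi$ and have means $\bar G(u_-)$ and $\bar G(u_+)$. So the adjoint of $\mathcal L$ is $\mathcal L^*-[\bar G]$.

Now differentiate $e^{-t'[\bar G]}\int(P_{t'}^*F)(P_{t-t'}\phi)\,d\Pi$ in $t'$. This is justified because, by (2.1) and the Poisson bound, both functions are approximated by local ones superexponentially fast, and $P_{t'}^*F$ decays superexponentially in $|h(0)|$. General $F$ follow by a monotone class argument. ∎

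The next proposition is the main new estimate. It says that a disturbance leaves essentially no trace on the far side of a line from which the characteristics carry it away.

**Proposition 5.2.** *Let $\rho\in(0,1)$, $\sigma>j'(\rho)$ and $0<4\ell<K$. Suppose that the initial heights are deterministic on $[-KN,-4\ell N]$, with independent Bernoulli increments of density $\rho$ elsewhere. Suppose also that they have a limiting profile $g$ such that*
$$U_tg(x)=\rho x-tj(\rho)\qquad\text{for }0\le t\le T,\ x\ge\sigma t-4\ell.$$
*Then there is $c>0$ such that, for large $N$ and all $t\le T$, resampling the increments of $h(Nt,\cdot)$ to the right of $(\sigma t-\ell)N$ independently, with density $\rho$, changes its law by at most $e^{-cN}$ in total variation.*

*Proof.* The initial law is $f_0\,\mathfrak m_\rho$, where $f_0\le e^{CN}$ is local. By Lemma 5.1, the density at time $Nt$ is $P^*_{Nt}f_0$. By (2.1) and the Poisson bound, this is within $e^{-N}$ in $L^1(\mathfrak m_\rho)$ of a function of the heights in $[-M'N,M'N]$, for $M'$ large. So it suffices to consider the marginal on this window. By (2.1) again, we may then work on a segment $(-MN,MN]$ with $M$ large.

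By Corollary 1.2 and Hoeffding's inequality, for each $\varepsilon>0$,
$$|h^N(t,x)-\rho x+tj(\rho)|\le\varepsilon\quad\text{for }t\le T,\ \sigma t-4\ell\le x\le M',\tag{5.1}$$
except with exponentially small probability.

We use Section 2 with reference density $\rho$ and $J=\mu r$. In microscopic variables, the weight is
$$\psi=(1+e^{z_1}+e^{z_2}+e^{z_3})^{-1},$$
where
$$\begin{aligned}\omega z_1&=h-\rho x+tj(\rho)-\beta(x-\sigma t+2\ell N),\\\omega z_2&=x+Vt-MN/2,\\\omega z_3&=-(x-\sigma t+3\ell N).\end{aligned}$$
Here $\beta>0$ is small and $V,\omega$ are large, all independent of $N$. We take $M/2>M'+VT+1$.

For $l=1,2,3$, define
$$F_l=\omega\big(\partial_tz_l\,s+\partial_xz_l\,Q+\partial_hz_l\,(uQ-js)\big).$$
Explicitly,
$$F_1(u)=D(u,\rho)+\beta(\sigma s-Q)(u),\qquad F_2=Vs+Q,\qquad F_3=\sigma s-Q.$$
Near $u=\rho$ we have $\sigma s-Q\ge cs$, because $\sigma>j'(\rho)$. Away from $\rho$, $D(u,\rho)$ is bounded below. Also $|Q|\le c_0s$. We can therefore fix $\beta$ and $V$ so that
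$$F_1,F_2\ge c_1s\quad\text{on }[0,1]\tag{5.2}$$
for some $c_1>0$.

Let $k^l=\psi^2e^{z_l}$ and $k=\sum_lk^l=\psi(1-\psi)$. Then $\nabla\psi=-\sum_lk^l\nabla z_l$, the second derivatives of $\psi$ are $O(k/\omega^2)$, and $\log k$ has Lipschitz constant $O(1/\omega)$. On block $y$ we can thus write
$$\psi^y=\Big(\psi_y-\frac{Ak_y}\omega\Big)+\frac{k_y}\omega\,a,\qquad a_i=A-\sum_l\frac{k^l_y}{k_y}\,\omega\big(i\,\partial_xz_l+S_i\,\partial_hz_l\big)+O(1/\omega)\ge0,$$
for a fixed large $A$. For large $\omega$, the first bracket is at least $\psi_y/2$.

Apply (2.3) to the first part. Apply the second assertion of Lemma 2.2, with $\delta=c_1/2$, to the second part. Using (5.2) and the boundedness of $F_3$, we get
$$\partial_t\psi_y\,s(u_y)+\mathcal N(rm_y,m_y;\psi^y)\le-\frac{\psi_y}2\mathcal D(m_y)+\frac{k_y}\omega\Big(-\frac{c_1}2s(u_y)+C\mathcal V(m_y)\Big)+Ck^3_y,$$
with $C$ independent of $\omega$.

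Sum over $y$, and estimate the terms with $\mathcal V$ by Lemma 2.3. Choose first the parameter $\delta$ of that lemma small, and then $\omega$ large. Since $k\le\psi$, those terms are absorbed by the two negative ones. Proposition 2.1 now gives
$$\Phi'\le C\sum_x\mathbb Ek^3_x+C\sum_{x\in\partial}\mathbb E\psi_x.$$
By continuity in the initial law, the integrated inequality also holds when that law is not strictly positive.

Both terms on the right are exponentially small. At the ends of the segment, $z_2$ or $z_3$ is at least $cN$. For the first term, use $k^3\le\min\{e^{-|z_3|},e^{-z_1}\}$. If $|x-\sigma t+3\ell N|\ge\ell N/2$, then $|z_3|\ge cN$. Otherwise $z_1\ge cN$ on the event (5.1).

The initial value $\Phi(0)$ is exponentially small too. Indeed, $u_x=\rho$ for $x\ge-4\ell N$, while $z_3\ge cN$ for smaller $x$. Hence $\Phi\le e^{-cN}$ up to time $NT$.

On the event (5.1) we have $\psi_x\ge1/2$ at time $Nt$ for all $(\sigma t-\ell)N\le x\le M'N$. So the sum of $\mathbb Es(u_x)$ over these $x$ is exponentially small. By the chain rule, this sum is the relative entropy of the law with respect to its resampled version, on the sites up to $M'N$. Pinsker's inequality completes the proof. ∎

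By the first symmetry of Section 2, the same statement holds with left and right interchanged when $\sigma<j'(\rho)$.

## 6. Cost of an antishock

The goal of this section is the following bound. The infimum in it is over all microscopic initial states.

**Proposition 6.1.** *For all $\sigma,a\in\mathbb R$ and $T,\varepsilon>0$,*
$$\liminf_{N\to\infty}\ \inf_{h(0,\cdot)}\ \frac1N\log\mathbb P\big(h^N(T,\sigma T)-h^N(0,0)\le aT+\varepsilon\big)\ge-T\,\Psi(\sigma,a).$$

We first show that a short interval can be brought into a known state at a cost proportional to its length.

By (A2), we may split off from the dynamics a clock of fixed rate on each bond, which produces a left jump whenever one is possible. *Closing* an interval means suppressing the boundedly many clocks which straddle one of its ends, while keeping the bond clocks in its interior. Over a time $t$ this has probability at least $e^{-Ct}$, and it makes the inside and the outside evolve independently.

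**Lemma 6.2.** *There is $C$ such that, in a closed interval of $n$ sites, for any initial configuration and any $t\ge Cn$, the particles occupy the leftmost sites at time $t$ with probability at least $e^{-Ct}$.*

*Proof.* Suppose there are $k$ particles, and normalize $h(0)=0$. We proceed in rounds indexed by $i=-3n,\dots,k$. At the start of round $i$ we require that the sites up to $l_i=\max\{0,i\}$ be occupied, that the sites beyond $l_i'=\min\{n,2k-i\}$ be empty, and that
$$Y_i=\sum_{x=l_i}^{l_i'}\exp\Big\{\frac1\omega\Big(\frac{x+i}2-h(x)\Big)\Big\}\le Y^*.$$
The constants $\omega$ and $Y^*$ are chosen below. The requirements hold initially if $Y^*\ge\omega+1$, and for $i=k$ they describe the desired state. The exponents are nonpositive at $l_i$ and $l_i'$, and they change by $1/(2\omega)$ from one site to the next.

Suppose the requirements hold for some $i<k$. If $l_i$ has to advance, then $Y_i\le Y^*$ forces a particle within distance $2\omega\log Y^*+1$ to its right. Similarly, if $l_i'$ has to retreat, there is a hole within that distance to its left.

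During one unit of time, close these bounded zones and force the left jumps which bring that particle and that hole into place. This has probability bounded below in terms of $\omega$ and $Y^*$. Forced jumps raise the heights. So, by the Poisson bound, the expectation of each term of $Y_i$ at most doubles if $\omega$ is large.

Next, close $(l_{i+1},l_{i+1}']$ for a time $T_0=A\omega$. Let $K$ be a large constant. Consider a site $x$ at distance at least $KT_0$ from the ends. By (2.1) and Corollary 1.2, with probability tending to one as $T_0\to\infty$, the quantity $h(x)-x/2$ ends up above
$$\min_{|y-x|\le c_0T_0}\big(h(y)-y/2\big)+|j(1/2)|\,T_0/2,$$
where the minimum refers to the start of this period. On the exceptional event we use the Poisson bound and the Cauchy–Schwarz inequality.

The largest term of $Y_i$ in a window is at most $C/\omega$ times the sum of the terms within distance $\omega$ of that window. The sites within distance $KT_0$ of the ends contribute at most a constant $C_*$, which does not depend on $Y^*$. Therefore
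$$\mathbb EY_{i+1}\le C(A+1)\big(e^{-|j(1/2)|A/2}+o(1)\big)Y_i+C_*,$$
where $o(1)\to0$ as $\omega\to\infty$ with $A$ fixed.

Choose $A$, and then $\omega$, so that the coefficient of $Y_i$ is at most $1/4$. Take $Y^*\ge4C_*$. Markov's inequality gives $Y_{i+1}\le Y^*$ with conditional probability at least $1/2$.

Each of the at most $4n$ rounds thus takes a bounded time and succeeds with probability bounded below. The final state has bounded total jump rate, so it can be held until time $t$ with probability at least $e^{-Ct}$. ∎

The next lemma sustains an antishock between two arbitrary outer configurations, provided that we may choose the initial state in a thin tube. In it $\Psi=\Psi(\sigma,a)$, and $W$ is given by (1.2).

**Lemma 6.3.** *Suppose that $0<u_-<u_+<1$ and $\ell>0$. Let $\xi^N$ be height functions with a limiting profile $g$ such that*
$$g=W(0,\cdot)\ \text{ on }[-4\ell,4\ell],\qquad U_tg(x)\ge W(t,x)\ \text{ for }t\le T,\ |x-\sigma t|\le4\ell.$$
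*Then, for each $\varepsilon>0$ and large $N$, there is an initial height function, equal to $\xi^N$ for $|x|\ge4\ell N$, from which*
$$\mathbb P\big(h^N(T,\sigma T)\le aT+\varepsilon\big)\ge e^{-N(T\Psi+\varepsilon)}.$$

*Proof.* Choose $K>4\ell+(c_0+|\sigma|)T$ so large that, by (2.1), the initial data outside $[-KN,KN]$ affect this probability by at most $e^{-N(T\Psi+\varepsilon+1)}$. Write $\mathfrak m_\pm=\mathfrak m_{u_\pm}$.

Let $f_0^-\mathfrak m_-$ be the law under which the heights agree with $\xi^N$ on $[-KN,-4\ell N]$ and have Bernoulli increments of density $u_-$ elsewhere. It satisfies the hypothesis of Proposition 5.2. Indeed, a minimizing segment in the Hopf–Lax formula which starts to the left of $-4\ell$ must cross the line $x=\sigma t-4\ell$, and there its value is at least $W$. Define $f_0^+$ symmetrically.

Fix a small $\delta=T/n$, and put $t_k=k\delta$ and $X_k=\sigma t_kN$. Let $\varphi^-_k$ be the average of $P^*_{Nt_k}f_0^-$ over the increments to the right of $X_k-\ell N$. It depends only on the heights up to that point. Define $\varphi^+_k$ symmetrically.

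Then $\varphi_0^\pm=f_0^\pm$, $0\le\varphi_k^\pm\le e^{CN}$ and $\int\varphi_k^\pm\,d\mathfrak m_\pm=1$. Since $P^*_t$ contracts $L^1(\mathfrak m_\pm)$, Proposition 5.2 gives
$$\big\|P^*_{N\delta}\varphi_k^\pm-\varphi^\pm_{k+1}\big\|_{L^1(\mathfrak m_\pm)}\le2e^{-cN}.\tag{6.1}$$
The constants here do not depend on $\delta$.

Let $\varepsilon_0\gg\varepsilon_1\gg\dots\gg\varepsilon_n$ be small tolerances, to be chosen. Let $F_k$ be the indicator that
$$|h(x)-NW(t_k,x/N)|\le\varepsilon_kN\quad\text{for }|x-X_k|\le\ell N/3.$$
Define
$$\mu_k=e^{-Nt_k[\bar G]}\,\varphi_k^-F_k\varphi_k^+\,\Pi.$$
By (2.2), $\Psi=[\bar G]-a[\theta]-\sigma[\log(1-u)]$. Hence
$$e^{-Nt_k[\bar G]}\,\Pi=e^{-N(t_k\Psi+O(\varepsilon_k))}\,\Pi_{X_k}\quad\text{on }\{F_k=1\}.\tag{6.2}$$

We will use the following elementary bound. If $A^-\ge0$ depends on the heights up to $X$, and $A^+\ge0$ on the heights from $X$ on, then conditioning on $h(X)$ gives
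$$\int A^-A^+\,d\Pi_X\le\int A^-d\mathfrak m_-\int A^+d\mathfrak m_+.\tag{6.3}$$
In particular, $\mu_0$ has mass at most $e^{C\varepsilon_0N}$.

Under $\varphi_n^\pm\mathfrak m_\pm$, the height at $X_n\pm\ell N$ is within $o(N)$ of the antishock with high probability, by Corollary 1.2. A Bernoulli walk with densities $u_\mp$ joins any two such values while satisfying $F_n=1$ with probability $e^{-o(N)}$. Thus
$$\mu_n(1)\ge e^{-N(T\Psi+C\varepsilon_n+o(1))}.\tag{6.4}$$

*Step 1: one round.* We claim that
$$F_{k+1}\cdot(\mu_kP_{N\delta})\ge\tfrac12\mu_{k+1}-\mathcal R_{k+1},\tag{6.5}$$
where $\mathcal R_{k+1}$ is a positive measure on $\{F_{k+1}=1\}$ with
$$\mathcal R_{k+1}(1)\le e^{-N(t_{k+1}\Psi-C\varepsilon_{k+1})}\,e^{-c\varepsilon_k^2N}.\tag{6.6}$$

By Lemma 5.1, we have to estimate $P^*_{N\delta}(\varphi_k^-F_k\varphi_k^+)$. Cut $\mathbb Z$ at $X_k\pm2\ell N/3$, and run the adjoint process independently in the three pieces. Let $A^-,A^0,A^+$ be the resulting expectations of the three factors. Choose $\delta$ so small that the probability in (2.1) beats the sup norms $e^{CN}$. Then, pointwise,
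$$\big|P^*_{N\delta}(\varphi_k^-F_k\varphi_k^+)-A^-A^0A^+\big|\le e^{-N},\qquad\big|A^\pm-P^*_{N\delta}\varphi_k^\pm\big|\le e^{-N}.$$

Let $\hat F$ be the indicator that $|h(x)-NW(t_{k+1},x/N)|\le\varepsilon_kN/2$ for $|x-X_{k+1}|\le2\ell N/3$. By Corollary 1.2 and the second symmetry of Section 2, the adjoint process follows the backward Hopf–Lax evolution
$$f\mapsto\max_y\{f(y)-\delta L((y-\cdot)/\delta)\}.$$
This map contracts the sup norm and has finite speed. It takes $W(t_{k+1},\cdot)$ to $W(t_k,\cdot)$, because $W$ is a maximum of two affine solutions. Hence $A^0\ge\frac12\hat F$ for large $N$.

Writing $\varphi^\pm=\varphi_{k+1}^\pm$, we obtain
$$2A^-A^0A^+\ge\varphi^-\varphi^+-|A^--\varphi^-|A^+-\varphi^-|A^+-\varphi^+|-(1-\hat F)\varphi^-\varphi^+.$$
Integrate the last three terms over $\{F_{k+1}=1\}$ against $\Pi_{X_{k+1}}$. On this set $h(X_{k+1})$ takes at most $CN$ values. By (6.1) and (6.3), the first two terms give at most $e^{-cN}$.

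For the third term, the increments within distance $2\ell N/3$ of $X_{k+1}$ must deviate from their mean by at least $\varepsilon_kN/4$. Condition on these increments. Then (6.3) and Hoeffding's inequality give the bound $e^{-c\varepsilon_k^2N}$. Together with (6.2), this proves (6.5) and (6.6).

*Step 2: the errors cannot catch up.* Put $\lambda=[\theta]$ and $v=\lambda^{-1}\int_{u_-}^{u_+}u\,d\theta$. Restricting the integral which defines $\Psi(\sigma',a')$ to $[u_-,u_+]$ shows that
$$L_\lambda(\sigma')\ge a+\Psi/\lambda+v(\sigma'-\sigma)\quad\text{for all }\sigma'.$$
Also $W(t,x)\ge at+v(x-\sigma t)$. By Corollary 4.2, a solution which goes from $\{F_k=1\}$ to $\{F_{k+1}=1\}$ in time $\delta$ has cost at least $\delta\Psi-2\lambda\varepsilon_k$.

Let $B_k(h)$ be the probability, starting from $h$ at time $Nt_k$, that $F_i=1$ at time $Nt_i$ for all $i>k$. The upper bound in Theorem 1.1, made uniform by the subsequence argument, gives
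$$B_k\le e^{-N((T-t_k)\Psi-Cn\varepsilon_k)}\quad\text{on }\{F_k=1\}$$
for large $N$. Combining this with (6.5) and (6.6),
$$\int B_k\,d\mu_k\ge\frac12\int B_{k+1}\,d\mu_{k+1}-e^{-N(T\Psi+c\varepsilon_k^2-Cn\varepsilon_{k+1})}.$$

Choose $\varepsilon_0$ small in terms of $\varepsilon$, and then successively $\varepsilon_{k+1}\ll\varepsilon_k^2/n$. All the errors are then negligible compared with (6.4), and
$$\int B_0\,d\mu_0\ge e^{-N(T\Psi+C\varepsilon_0)}.$$
Since $\mu_0$ has mass at most $e^{C\varepsilon_0N}$, some $h$ in its support has $B_0(h)\ge e^{-N(T\Psi+\varepsilon/2)}$. This $h$ agrees with $\xi^N$ for $4\ell N\le|x|\le KN$. By the choice of $K$, we may set it equal to $\xi^N$ further out. ∎

*Proof of Proposition 6.1.* We may assume that $\Psi<\infty$. By the subsequence argument, we may also assume that $h^N(0,\cdot)\to g$ with $g(0)=0$. Increasing $a$ slightly, we may take $a>\max\{0,\sigma\}$.

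Let $t_0$ be the last minimizer of $U_tg(\sigma t)-at$ on $[0,T]$. The minimum is nonpositive. If $t_0=T$, the claim follows from Corollary 1.2; by (4.1), this is the case when $\Psi=0$. Otherwise, use Corollary 1.2 and the Markov property to restart at $(t_0,\sigma t_0)$. We may thus assume that $0<u_-<u_+<1$ and
$$U_tg(\sigma t)\ge at,\qquad0\le t\le T.\tag{6.7}$$
Testing (6.7) with segments of speeds $j'(u_\mp)$ shows that $g(M)\ge u_-M$ and $g(-M)\ge-u_+M$ for small $M>0$.

Fix $a'<a$ close to $a$. Let $u'_\pm$ and $W'$ correspond to $(\sigma,a')$, and put $\beta=\min\{u_-',1-u_+'\}>0$. Choose $M$ small, and then $\ell$ much smaller than $M$.

First close the intervals $(-MN,0]$ and $(0,MN]$, and sort both by Lemma 6.2. The profile then dominates $g$ on $[-M,M]$, and it equals $\max\{0,x\}$ on $[-\beta M,\beta M]$.

Next close the inner interval $(-4\ell N/\beta,4\ell N/\beta]$, holding the rest of $(-MN,MN]$ fixed. By Lemma 6.2 for the reflected adjoint, the adjoint process takes any configuration of the inner interval with the same particle number to its present state, in time $CMN$, with probability at least $e^{-CMN}$. By (A1), the total jump rates of a closed interval and of its adjoint differ by a bounded amount. Reversing paths, we see that any such configuration is *reached* with probability at least $e^{-CMN}$.

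So, at a time $T_1N$ with $T_1=CM$, we can prescribe the inner interval with probability at least $e^{-CMN}$, independently of the evolution outside $(-MN,MN]$.

That outer evolution has only been conditioned on an event of probability at least $e^{-CN}$. By the upper bound, it is therefore close to a solution with high probability. Solutions are nondecreasing in time, since $j\le0$. So every limiting outer profile is at least $g$.

Give the inner interval the profile $\max\{0,\,x,\,4\ell+W'(0,x)\}$, and let $g_1$ be the resulting limiting profile. Then $g_1\ge4\ell+W'(0,\cdot)$ on $[-\beta M,\beta M]$, with equality on $[-4\ell,4\ell]$, and $g_1\ge g$ outside $[-\beta M,\beta M]$. We claim that
$$U_tg_1(x)\ge4\ell+W'(t,x)\quad\text{for }t\le T,\ |x-\sigma t|\le4\ell.$$
For a minimizer $y$ in $[-\beta M,\beta M]$, this follows from (4.1) for $W'$. A minimizer outside that interval requires $t\ge cM$. By (6.7) it then gives at least
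$$at-4\ell\ge a't+c(a-a')M-4\ell,$$
which is enough when $\ell$ is small.

Lemma 6.3 now applies, with $a'$ in place of $a$, time horizon $T-T_1$, and heights shifted by $4\ell$. For each admissible outer configuration it provides a state of the inner interval, and we prescribe that state. Altogether,
$$\mathbb P\big(h^N(T,\sigma T)\le aT+CM\big)\ge e^{-N(T\Psi(\sigma,a')+CM)}$$
for large $N$. Since $\Psi(\sigma,a')\to\Psi(\sigma,a)$ as $a'\uparrow a$, and $M$ can be taken arbitrarily small, the proposition follows. ∎

## 7. Lower bound

We now steer the process along a given solution. It is slowed down on finitely many of the curves of Proposition 4.1, and only at times when it is not already below its target.

*Proof of the lower bound in Theorem 1.1.* Let $I(h)<\infty$ and $\varepsilon>0$. Choose compact sets $K_i\subset E_i$, empty for $i>n$, such that
$$e=\sup_i\Delta_i\mathbf 1_{E_i\setminus K_i}\quad\text{satisfies}\quad\int_0^Te\,dt\le\varepsilon.$$
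This is possible by Proposition 4.1(a). Let $\tilde a_i=a_i$ on $K_i$, and $\tilde a_i=L(\gamma_i')$ elsewhere.

Divide $[0,T]$ into steps $[t_k,t_{k+1}]$ of small length $\delta$. For a path $f$, call $i$ *active* in step $k$ if the step meets $K_i$ and $(f-h)(t_k,\gamma_i(t_k))\ge0$. The graphs over the $K_i$ are disjoint compact sets. So, for small $\delta$, the active points $\gamma_i(t_k)$ of one step are more than $5\sqrt\delta$ apart. Call the step *good* if the following two conditions hold.

(i) For each active $i$,
$$f(t_{k+1},\gamma_i(t_{k+1}))-f(t_k,\gamma_i(t_k))\le\int_{t_k}^{t_{k+1}}\tilde a_i\,dt+\delta^2.$$

(ii) For all $|x|\le1/\delta$ at distance at least $2\sqrt\delta$ from the active points,
$$f(t_{k+1},x)\ge U_\delta f(t_k,\cdot)(x)-\delta^2.$$

We first bound the probability that a step is good for $f=h^N$, given the state at its start. For each active $i$, run the process using only the clocks within macroscopic distance $\sqrt\delta$ of $\gamma_i(t_k)$. By Proposition 6.1, (2.1) and Jensen's inequality for $\Psi$, it satisfies (i) with probability at least
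$$\exp\Big\{-N\Big(\int_{t_k}^{t_{k+1}}\Psi_i\,dt+o(1)\Big)\Big\}.$$
The process using only the remaining clocks satisfies (ii) with probability at least $1/2$, by Corollary 1.2 and (2.1).

These events are independent, and the product of their probabilities is at least $e^{-Cn\delta N}$. By (2.1), the true process agrees with the truncated ones at all the relevant points, except with probability at most $e^{-\sqrt\delta N}$. This is negligible for small $\delta$. By the Markov property and Proposition 4.1(a), all steps are good with probability at least $e^{-N(I(h)+o(1))}$.

Let $\mathcal K=\{I\le I(h)+1\}$. Let $\mathcal G_\delta$ be the set of paths for which all steps are good and which lie within $\delta^2$ of an element of $\mathcal K$ on $[0,T]\times[-2/\delta,2/\delta]$. By the upper bound, we still have
$$\mathbb P(h^N\in\mathcal G_\delta)\ge e^{-N(I(h)+o(1))}.$$

Take $f_\delta\in\mathcal G_\delta$ with $\delta\to0$. By compactness, $f_\delta\to w\in\mathcal K$ along a subsequence. We claim that $h\le w\le h+\varepsilon$. Since $\varepsilon$ is arbitrary, this proves the lower bound for every neighborhood of $h$.

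For the first inequality, let $d_k$ be the infimum of $(f_\delta-h)(t_k,x)$ over $|x|\le1/\delta-c_0t_k$. Away from the active points, use (ii) together with $h(t_{k+1},\cdot)\le U_\delta h(t_k,\cdot)$. Near an active point, use the definition of activity and the uniform Lipschitz bound on $\mathcal K$. This gives
$$d_{k+1}\ge\min\{d_k-\delta^2,\,-C\sqrt\delta\}.$$
As $d_0\ge-\delta^2$, it follows that $w\ge h$.

For the second inequality, consider a closed time interval on which $D_i(t)=(w-h)(t,\gamma_i(t))$ is positive. For small $\delta$, the index $i$ is active in each step inside this interval which meets $K_i$. In the other steps we use (4.1). Summing over the steps and letting $\delta\to0$ shows that $\frac d{dt}w(t,\gamma_i(t))\le\tilde a_i$ a.e. on the interval.

Thus $D_i'\le e$ a.e. on $E_i\cap\{D_i>0\}$, for every $i$. Proposition 4.1(b) gives $w\le h+\varepsilon$. ∎

## 8. Moment formulas

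*Proof of Theorem 1.3.* The Poisson bound verifies the moment condition in Varadhan's lemma. By the upper bound and Corollary 4.2,
$$\limsup_{N\to\infty}\frac1N\log\mathbb E\,e^{-\lambda h(Nt,Nx)}\le-\inf_h\{\lambda h(t,x)+I(h)\}\le-\lambda U_t^\lambda g(x).$$
Conversely, apply Proposition 6.1 along the segment from $(0,y)$ to $(t,x)$. The lower limit is then at least
$$-\lambda\big(g(y)+at\big)-t\,\Psi\big((x-y)/t,a\big).$$
Optimizing over $a$ and $y$ proves the first statement.

To evaluate the limit we compute the Legendre transform $j_\lambda$ of $L_\lambda$. It is infinite outside $[0,1]$. For $v\in(0,1)$, choose $u_-<u_+$ such that
$$\int_{u_-}^{u_+}d\theta=\lambda,\qquad\int_{u_-}^{u_+}u\,d\theta=\lambda v.$$
For all $\sigma$ and $a$,
$$\Psi(\sigma,a)\ge\lambda(\sigma v-a)-\int_{u_-}^{u_+}j\,d\theta,$$
with equality when $\sigma u-a$ is the chord of $j$ over $[u_-,u_+]$. Therefore
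$$j_\lambda(v)=\frac1\lambda\int_{u_-}^{u_+}j\,d\theta .$$

The two constraints give $u_-=(e^{\lambda v}-1)/(e^\lambda-1)$ and $u_+=e^{\lambda(1-v)}u_-$. For ASEP we have $j\,d\theta=-\gamma\,du$, and so
$$\lambda j_\lambda(v)=-\gamma\,\frac{(1-e^{-\lambda v})(1-e^{-\lambda(1-v)})}{1-e^{-\lambda}}.$$
This extends by continuity to $v=0$ and $v=1$.

The half-flat profile $g(y)=\max\{0,y\}/2$ is convex. Its Legendre transform vanishes on $[0,1/2]$ and is infinite elsewhere. By convex duality,
$$U_1^\lambda g(x)=\max_{0\le v\le1/2}\{vx-j_\lambda(v)\}.$$
Taking $e^{-\lambda}=\tau^m$ gives (1.3). ∎
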